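\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{thm}{Theorem}

\newcommand{\nc}{\newcommand}
\nc{\ssec}{\subsection}
\nc{\sssec}{\subsubsection}
\nc{\on}{\operatorname}
\nc{\ol}{\overline}
\nc{\wh}{\widehat}
\nc{\Fq}{{\mathbb F}_q}
\nc{\Ql}{\ol{\mathbb Q}_\ell}
\nc{\GG}{{\mathbb G}}
\nc{\EE}{{\mathbb E}}
\nc{\HH}{{\mathbf H}}
\nc{\bG}{{\mathbf G}}
\nc{\bK}{{\mathbf K}}
\nc{\bI}{{\mathbf I}}
\nc{\fZ}{{\mathfrak Z}}
\nc{\cA}{{\mathcal A}}
\nc{\cD}{{\mathcal D}}
\nc{\cE}{{\mathcal E}}
\nc{\cF}{{\mathcal F}}
\nc{\cK}{{\mathcal K}}
\nc{\cL}{{\mathcal L}}
\nc{\cM}{{\mathcal M}}
\nc{\cP}{{\mathcal P}}
\nc{\cR}{{\mathcal R}}
\nc{\cS}{{\mathcal S}}
\nc{\cT}{{\mathcal T}}
\nc{\cX}{{\mathcal X}}
\nc{\cY}{{\mathcal Y}}
\nc{\Gr}{\on{Gr}}
\nc{\Fl}{\on{Fl}}
\nc{\Hk}{\on{Hk}}
\nc{\Conv}{\on{Conv}}
\nc{\Fr}{\on{Fr}}
\nc{\Sat}{\on{P}_{K_0}(\Gr)}
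\nc{\res}{\on{res}}
\nc{\rk}{\on{rk}}
\nc{\pr}{\on{pr}}

\title[Central sheaves of arbitrary level]
{Construction of central elements in Hecke algebras of arbitrary level via nearby cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section*{Introduction}

\ssec{Overview}

Fix a connected reductive group $G$ over $\Fq$ and put $F=\Fq((t))$. Let $\HH$ be the convolution algebra of locally constant, compactly supported $\Ql$--valued measures on $G(F)$. The endomorphisms of $\HH$ as a bimodule form the Bernstein center $\fZ$ (cf. \cite{Be}). An element of $\fZ$ gives a central element in the Hecke algebra of every compact open subgroup. In particular, $\fZ$ maps to the spherical Hecke algebra $\HH_{sph}$.

In \cite{Ga1}, Gaitsgory used nearby cycles to attach a perverse sheaf $Z(\cS)$ on the affine flag variety to every spherical perverse sheaf $\cS$ on the affine Grassmannian. His main theorem says that convolution with $Z(\cS)$ preserves perversity, that $Z(\cS)$ is central, that $Z$ respects convolution, and that $Z(\cS)$ pushes forward to $\cS$. On functions, this lifts $\HH_{sph}$ to the center of the Iwahori--Hecke algebra.

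The theorem has since been extended to parahoric subgroups of ramified groups and to mixed characteristic (\cite{Zhu}, \cite{HR}, \cite{ALWY}), to general coefficients (\cite{AR}), and to monodromic sheaves at the level of the pro-unipotent radical of the Iwahori subgroup (\cite{Bez}, \cite{Sal}, \cite{DT}, \cite{Fu}). All these versions concern representations of depth zero. Here we prove the theorem {\it at every level}, with no assumption on $G$ or on the characteristic. On functions, we obtain lifts of $\HH_{sph}$ to the entire Bernstein center.

\medskip

The difficulty is that convolution at deep level is a direct image under a non-proper map, so it need not commute with nearby cycles. Indeed, the literal generalization is false already for $G=\GG_m$: the nearby cycles that ought to define $Z(\cS)$ vanish (Sect.~\ref{counter}).

We therefore work with an endofunctor $Z_\cS$ of the category of sheaves on the loop group, which plays the role of convolution with $Z(\cS)$. We define a two-sided ideal of {\it restricted} complexes, by a condition of equivariance against characters with closed orbits, and prove two things. First, on this ideal $Z_\cS$ has the properties found by Gaitsgory; the Fourier transform takes the place of properness. Second, nothing is lost on the level of functions: the traces of Frobenius of restricted complexes span all of $\HH$.

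In this way each Frobenius element $\gamma$ of the Weil group gives a homomorphism $z_\gamma:\HH_{sph}\to\fZ$. We expect $z_\gamma$ to describe the value at $\gamma$ of the Langlands parameters of Genestier and Lafforgue \cite{GL}. That comparison is not proved here.

\ssec{Conventions} \label{conventions}

We work over $k=\ol{\mathbb F}_q$, of characteristic $p$, and {\it rational} means defined over $\Fq$. Complexes are bounded constructible $\Ql$--complexes. A subcategory is {\it thick} if it is triangulated and closed under direct summands. Algebraic groups are affine and reduced, and subgroups are closed. The rank $\rk H$ is the dimension of a maximal torus of $H$. We do not distinguish a variety from its perfection.

A {\it character} of a connected group $J$ is a multiplicative local system $\chi$ of rank one. A {\it pair} in $H$ is a connected subgroup $J\subset H$ together with a character $\chi$. A complex $\cF$ on a $J$--stack is {\it $(J,\chi)$--equivariant} if its pull-back under the action map is isomorphic to $\chi\boxtimes\cF$. The characters of a connected unipotent group $A$ form its Serre dual $A^*$. The facts we need about unipotent groups are collected in the Appendix.

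\smallskip

Let $X={\mathbb A}^1$, with coordinate $y$. For a stack $\cY$ over $X$ we write $\cY^\circ$ for its part over $X\setminus 0$, and $\Psi$ for the full functor of nearby cycles at $0$. It is t-exact as a functor from the generic fiber to the special fiber, and it commutes with smooth pull-backs and with external products over $X$ (cf. \cite{Il}, Sect.~4).

We say that {\it $f_!$ commutes with $\Psi$ on $\cF$} if the canonical map $f_!\Psi(\cF)\to\Psi(f_!\cF)$ is an isomorphism. This holds when $f$ is proper, and it can be checked after a smooth surjective base change on the target. By the K\"unneth formula it also holds for the map $f\times\on{id}_\cY$ and a complex $\cA\boxtimes\cF$, where $f$ is any map of varieties and $\cF$ is a complex on $\cY^\circ$.

\ssec{Acknowledgments}

Several ideas are borrowed. The functor $Z_\cS$ is the deep level form of the functor ${\mathcal C}_{\Fl}$ of \cite{Ga1}, where the use of nearby cycles is credited to Beilinson, Haines and Kottwitz. The word ``restricted'', and the expectation that such a condition is needed, come from the program described in \cite{Ga2} and \cite{GRV}; we do not compare our definition with theirs. Eteve and Xue \cite{EX} proved, by another method, that nearby cycles commute with direct images on stacks of shtukas.

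The Fourier transform argument and the reduction process below are adapted from Boyarchenko and Drinfeld (\cite{Bo}, \cite{BD}). Moving a point of the building along a destabilizing cocharacter is the method of Moy and Prasad \cite{MP}. For large $p$ there are types far more explicit than the pairs we use (\cite{Yu}, \cite{Fi}). The use of the Springer sheaf in Sect.~\ref{proofsII} follows \cite{MV}.

\section{Formulation of the results}

\ssec{Sheaves on the loop group}

\sssec{}

Let $LG$ be the loop group, $K_0\subset LG$ the arc group, and $K_n\subset K_0$ the $n$-th congruence subgroup. Let $I\subset K_0$ be the Iwahori subgroup attached to a rational Borel subgroup. Put $\Gr=LG/K_0$ and $\Fl=LG/I$. We write $\Sat$ and $\on{P}_I(\Fl)$ for the categories of equivariant perverse sheaves. Complexes on indschemes are always supported on subschemes of finite type.

For $n\geq 1$ let $\cD_n$ be the $K_n$--equivariant derived category of $LG/K_n$, with its perverse t-structure. It is monoidal under convolution with compact supports, denoted $\star$, and its unit is the $\delta$--sheaf $\delta_n$. The $!$--pull-back $\cD_n\to\cD_{n+1}$ is fully faithful and respects $\star$. We set $\cD=\cD(G)=\bigcup_n\cD_n$.

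An object $\cA\in\cD(G\times G)$ acts on $\cD$ by two-sided convolution $\cT\mapsto\cA\circ\cT$. This is the $!$--direct image of the twisted product of $\cA$ and $\cT$ under $((a,b),g)\mapsto agb$. Thus $(\cA_1\boxtimes\cA_2)\circ\cT=\cA_1\star\cT\star\cA_2$.

If $\cT\in\cD_n$ has a Weil structure, let $f_\cT\in\HH$ be its trace of Frobenius, multiplied by the Haar measure that gives $K_n(\Fq)$ volume $1$. It does not depend on $n$, and $f_{\cT_1\star\cT_2}=f_{\cT_1}\star f_{\cT_2}$. Likewise, a Weil object $\cS$ of $\Sat$ defines $f_\cS\in\HH_{sph}$.

\sssec{}

Let $(J,\chi)$ be a pair in an algebraic group $H$. A {\it chain} for $(J,\chi)$ ending at $Q$ is a sequence of subgroups
$$H=H^0\supset H^1\supset\dots\supset H^r=Q\supset J$$
in which each step is of one of two kinds:

\smallskip

\noindent (i) $H^i/H^{i+1}$ is proper.

\smallskip

\noindent (ii) There is a connected unipotent subgroup $A^i\subset J$, normal in $H^i$, such that the $H^i$--orbit of $\chi|_{A^i}$ is closed in $(A^i)^*$, and $H^{i+1}$ is the stabilizer of $\chi|_{A^i}$ in $H^i$.

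\smallskip

We call the pair {\it closed} if it has a chain ending at $J$. A product of closed pairs is closed, and so is the preimage of a closed pair under a surjection with connected unipotent kernel. Hence we can speak of closed pairs in a parahoric subgroup $P\subset LG$, or in $P\times P$: they are the preimages of closed pairs in finite-dimensional quotients by pro-unipotent subgroups.

For example, $(I,\chi)$ is closed for every $\chi$. So is the pair formed by the pro-unipotent radical of $P$ and the character defined by a stable functional, in the sense of \cite{RY}.

\sssec{}

The group $I\times I$ acts on $LG$ by $(a,b)\cdot g=agb^{-1}$. We call $\cE\in\cD$ {\it elementary} if it is $(J,\chi)$--equivariant for a closed pair $(J,\chi)$ in $P\times P$, where $P\supset I$ is a parahoric subgroup and $J\subset I\times I$.

Let $\cD^{res}\subset\cD$ be the thick subcategory generated by the objects $\cA\circ\cE$, with $\cE$ elementary and $\cA\in\cD(G\times G)$ arbitrary. Its objects are called {\it restricted}. It is stable under all the functors $\cA\circ(\cdot)$, so it is a two-sided ideal in $\cD$.

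\ssec{The functors $Z_\cS$}

\sssec{}

Our main result is the following.

\begin{thm} \label{main}
There are triangulated functors $Z_\cS:\cD\to\cD$, functorial in $\cS\in\Sat$ and equipped with an action of the inertia group of $F$, such that:

\smallskip

\noindent{\rm (a)} $Z_\cS$ preserves each $\cD_n$ and is t-exact on it. It also preserves $\cD^{res}$.

\smallskip

\noindent{\rm (b)} For $\cT\in\cD^{res}$ and any $\cA\in\cD$ there are canonical isomorphisms
$$\cA\star Z_\cS(\cT)\simeq Z_\cS(\cA\star\cT),\qquad Z_\cS(\cT)\star\cA\simeq Z_\cS(\cT\star\cA).$$
In particular, $Z_\cS(\cT_1)\star\cT_2\simeq\cT_1\star Z_\cS(\cT_2)$ for $\cT_1,\cT_2\in\cD^{res}$.

\smallskip

\noindent{\rm (c)} For the unit $\delta\in\Sat$ we have $Z_\delta=\on{Id}$. For $\cT_1,\cT_2\in\cD^{res}$ there is a canonical isomorphism
$$Z_{\cS_1}(\cT_1)\star Z_{\cS_2}(\cT_2)\simeq Z_{\cS_1\star\cS_2}(\cT_1\star\cT_2).$$

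\smallskip

\noindent{\rm (d)} The pull-back to $LG/K_1$ of any $\cT\in\on{P}_I(\Fl)$ is restricted. The functor $Z_\cS$ sends it to the pull-back of $Z(\cS)\underset{\Fl}\star\cT$, where $Z$ is Gaitsgory's functor.

\smallskip

\noindent{\rm (e)} The measures $f_\cT$, for $\cT$ a restricted Weil complex, span $\HH$.

\smallskip

The isomorphisms in {\rm (b)} and {\rm (c)} commute with the inertia group.
\end{thm}

\sssec{}

For the Hecke category of a single closed pair, the result takes the same form as in \cite{Ga1}. Let $(J,\chi)$ be a closed pair in a parahoric subgroup $P\supset I$, with $J\subset I$. Take $n$ so large that $K_n\subset J$ and $\chi$ descends to $J/K_n$.

Let $\on{P}_\chi$ be the category of perverse sheaves on $LG/K_n$ that transform by $\chi$ under right multiplication by $J$. Let $\on{P}_{\chi,\chi}$ consist of those that also do so under left multiplication. The twisted product of $\cT_1\in\on{P}_\chi$ and $\cT_2\in\on{P}_{\chi,\chi}$ descends, after a shift, to a perverse sheaf on $LG\overset{J}\times LG/K_n$. We denote its $!$--direct image on $LG/K_n$ by $\cT_1\underset{J}\star\cT_2$. The unit for this operation is $\delta_\chi=\chi[\dim J/K_n]$.

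\begin{thm} \label{pairs}
The formula $Z_\chi(\cS)=Z_\cS(\delta_\chi)$ defines a functor $\Sat\to\on{P}_{\chi,\chi}$ with the following properties:

\smallskip

\noindent{\rm (a)} $\cT\underset{J}\star Z_\chi(\cS)$ is perverse for every $\cT\in\on{P}_\chi$.

\noindent{\rm (b)} $Z_\chi(\cS)\underset{J}\star\cT\simeq\cT\underset{J}\star Z_\chi(\cS)$ canonically, for every $\cT\in\on{P}_{\chi,\chi}$.

\noindent{\rm (c)} $Z_\chi(\delta)=\delta_\chi$, and $Z_\chi(\cS_1)\underset{J}\star Z_\chi(\cS_2)\simeq Z_\chi(\cS_1\star\cS_2)$ canonically.
\end{thm}

The case $J=I$, $\chi=1$ is Theorem 1(a)--(c) of \cite{Ga1}.

\sssec{}

Let $\gamma$ be an element of the Weil group of $F$ lifting the geometric Frobenius. If $\cS$ and $\cT$ have Weil structures, then $\gamma$ defines one on $Z_\cS(\cT)$.

\begin{thm} \label{center}
There is a unique algebra homomorphism $z_\gamma:\HH_{sph}\to\fZ$ such that
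$$z_\gamma(f_\cS)\cdot f_\cT=f_{Z_\cS(\cT)}$$
for all Weil objects $\cS\in\Sat$ and $\cT\in\cD^{res}$. It is a section of $\fZ\to\HH_{sph}$.
\end{thm}

\sssec{}

The following example, which is not used later, shows that the monodromy can now be wild. Let $G=GL(2)$, with $p$ odd. Let $J$ consist of the elements of $I$ with leading terms $\left(\begin{smallmatrix}a&b\\ ct&a\end{smallmatrix}\right)$, and let $\chi$ be the Artin--Schreier sheaf of the function $(b+c)/a$. This pair is closed. Let $\cS$ be the constant perverse sheaf on the projective line of lattices of colength one.

In the family constructed below, $\cS\boxtimes\delta_\chi$ lives on matrices of the above shape whose determinant is $t-y$ times a unit. This forces $a=vy^{1/2}$, with $v^2\equiv bc$ modulo $y^{1/2}$. For $u=b/v$ we get
$$(b+c)/a=(u+u^{-1})\,y^{-1/2}+(\text{a regular function}).$$
The critical points are $u=\pm1$. By stationary phase, $Z_\chi(\cS)$ is a shifted local system of rank two on $J\cdot\left(\begin{smallmatrix}0&1\\ t&0\end{smallmatrix}\right)$. Wild inertia acts on it by the Artin--Schreier characters of $\pm 2y^{-1/2}$, as it does on the Kloosterman sheaf.

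\section{Construction-I}

\ssec{The family of Hecke stacks}

\sssec{}

For a ring $R$ and $y\in X(R)$, let $R_y$ be the completion of $R[t]$ along the ideal generated by $t(t-y)$. Define groups over $X$ by
$$\bG(R,y)=G\bigl(R_y[1/t(t-y)]\bigr),\qquad \bK_0(R,y)=G(R_y).$$
Let $\bK_n$ and $\bI$ be the preimages of $K_n$ and $I$ in $\bK_0$ under $R_y\to R[[t]]$. Fix $n\geq 1$ and put $I_n=I/K_n$, so that $\bI/\bK_n=X\times I_n$.

The quotient $\bG/\bI$ is the indscheme $\Fl'_X$ of \cite{Ga1}, Sect.~3. It is ind-proper over $X$, and $\bG/\bK_n$ is an $I_n$--torsor over it. We put
$$\Hk=\bK_n\backslash\bG/\bK_n.$$
The group $I_n\times I_n$ acts on $\Hk$ over $X$. As usual, a complex on $\Hk$ is an equivariant complex on a $\bK_n$--stable closed subscheme of finite type in $\bG/\bK_n$. On such a subscheme $\bK_n$ acts through a quotient that is smooth and of finite type over $X$.

The fiber of $\Hk$ at $0$ is $K_n\backslash LG/K_n$. If $y$ is invertible, then $R_y=R[[t-y]]\times R[[t]]$. Hence
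\begin{equation} \label{fact}
\Hk^\circ=(X\setminus 0)\times(K_0\backslash LG/K_0)\times(K_n\backslash LG/K_n),
\end{equation}
and $I_n\times I_n$ acts through the last factor. For $\cS\in\Sat$ and $\cT\in\cD_n$, let $\cS\boxtimes\cT$ be the corresponding complex on $\Hk^\circ$, constant along $X\setminus 0$. We define
$$Z_\cS(\cT)=\Psi(\cS\boxtimes\cT).$$
The local field $\Fq((y))$ is identified with $F$ by $y\mapsto t$.

\sssec{} \label{easy}

The functor $Z_\cS$ is t-exact because $\Psi$ is. Since $\Psi$ commutes with smooth pull-backs, $Z_\cS$ is compatible with the embeddings $\cD_n\to\cD_{n+1}$ and preserves equivariance for any pair in $I\times I$. In particular, it takes elementary complexes to elementary complexes.

The pull-back of $\cT\in\on{P}_I(\Fl)$ is elementary, for the pair $(I\times I,1)$. The map $\bG/\bK_1\to\Fl'_X$ is smooth, so $Z_\cS$ sends this pull-back to that of the sheaf ${\mathcal C}_{\Fl}(\cS,\cT)$ of \cite{Ga1}. Theorem~\ref{main}(d) now follows from Proposition 6 of that paper.

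\sssec{} \label{constant}

Let $\bG'\subset\bG$ be the subgroup $G(R_y[1/t])$. By Beauville--Laszlo gluing, $\bG'/\bK_n=X\times LG/K_n$, and this is closed in $\bG/\bK_n$. Put $\Hk'=\bK_n\backslash\bG'/\bK_n$. Expansion in $t$ gives an $I_n\times I_n$--equivariant map $\Hk'\to K_n\backslash LG/K_n$.

The complex $\delta\boxtimes\cT$ is the pull-back of $\cT$ under this map. On the cover $X\times LG/K_n$ of $\Hk'$ it is constant along $X$. Therefore $Z_\delta=\on{Id}$.

\sssec{} \label{counter}

Parts (b) and (c) of Theorem~\ref{main} fail on the whole of $\cD$. Let $G=\GG_m$, and let $\cS^{\pm}$ be the $\delta$--sheaves at $t^{\pm 1}\in\Gr$. Multiplication by $t-y$ embeds $X\times K_0/K_n$ as a closed subscheme of $\bG/\bK_n$. In it, the support of $\cS^+\boxtimes\delta_n$ is the graph of $y\mapsto (t-y)^{-1}\bmod t^n$. The constant term $-1/y$ has a pole, so this graph is closed and does not meet the special fiber.

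Hence $Z_{\cS^+}(\delta_n)=0$. On the other hand $Z_{\cS^+\star\cS^-}(\delta_n)=\delta_n$, and by (d) the functor $Z_{\cS^+}$ does not kill the constant sheaf on $K_0/K_n$.

\ssec{The comparison maps}

Let $\Hk^N$ be the $N$-th power of $\Hk$ over $X$. Consider
$$\Hk^N\overset{r}\longleftarrow\Conv^N=\bK_n\backslash\bG\overset{\bK_n}\times\dots\overset{\bK_n}\times\bG/\bK_n\overset{m}\longrightarrow\Hk,$$
where $m$ is the multiplication. The functor $m_!r^*$ is the $N$--fold convolution, and over $X\setminus 0$ it is computed factor by factor in \eqref{fact}. Since $r$ is pro-smooth, we have a canonical map $m_!r^*\Psi\to\Psi m_!r^*$. Together with the K\"unneth formula and Sect.~\ref{constant}, it gives natural transformations
\begin{equation} \label{beta}
\cA\circ Z_\cS(\cT)\to Z_\cS(\cA\circ\cT),\qquad \cA\in\cD(G\times G),
\end{equation}
\begin{equation} \label{mu}
Z_{\cS_1}(\cT_1)\star Z_{\cS_2}(\cT_2)\to Z_{\cS_1\star\cS_2}(\cT_1\star\cT_2).
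\end{equation}
They commute with the Galois action. By transitivity of base change maps, they are compatible with iterated convolution and with the change of $n$. We will see in Sect.~\ref{proofsI} that they are invertible on restricted complexes.

\section{Construction-II} \label{consII}

In this section we construct the pairs needed for Theorem~\ref{main}(e). A rational pair $(A,\chi)$ {\it occurs} in a representation if the trace function of $\chi$ on $A(\Fq)$ acts by a nonzero operator.

\begin{prop} \label{exist}
Let $\pi$ be an irreducible smooth representation of $G(F)$. There exist a parahoric subgroup $P\supset I$, a finite-dimensional quotient $H$ of $P$ by a pro-unipotent subgroup, a pair $(A,\chi)$ in $H$ with $A$ unipotent, and a connected subgroup $H'\subset H$ normalizing $(A,\chi)$, all of them rational, such that:

\smallskip

\noindent{\rm (a)} The preimage of $(A,\chi)$ in $P$ occurs in $\pi$.

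\noindent{\rm (b)} $(A,\chi)$ has a chain ending at $H'$.

\noindent{\rm (c)} If $C$ is the unipotent radical of $H'$, then $V=C/A$ is commutative and killed by $p$, and the commutator map $V\to V^*$ defined by $\chi$ is an isogeny.
\end{prop}

\ssec{Reduction along the Moy--Prasad filtration}

\sssec{}

For a point $x$ of the reduced building of $G(F)$, let $G_x\supset G_{x,r}\supset G_{x,r+}$ be the Moy--Prasad groups, viewed as pro-algebraic groups. Put $U_x=G_{x,0+}$. Let $\sigma$ be an irreducible smooth representation of $U_x(\Fq)$.

Divide $G_x$ by a term of the filtration that acts trivially on $\sigma$. We get a group $H$ with unipotent radical $U$ and reductive quotient $L$. Let $s_0<\dots<s_{m-1}$ be the positive jumps that survive in $H$, and let $U_i\subset H$ be the image of $G_{x,s_i}$. Thus
$$U=U_0\supset U_1\supset\dots\supset U_m=1.$$
Each $W_i=U_i/U_{i+1}$ is a linear representation of $L$, and $U$ acts on it trivially.

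We construct, by descending induction on $i$, rational subgroups $H_i\supset N_i\supset A_i$ and rational characters $\chi_i$ of $A_i$ such that:
\begin{itemize}
\item $N_i$ and $A_i$ are connected subgroups of $U$, normal in $H_i$, and $A_i$ is the neutral component of $N_i\cap U_i$;
\item $\chi_i$ is fixed by $H_i$, and $(A_i,\chi_i)$ occurs in $\sigma$.
\end{itemize}
We start with $H_m=H$, $N_m=U$ and $A_m=1$.

Given the data for $i+1$, put $D_i=(N_{i+1}\cap U_i)^\circ$. The connected group $[N_{i+1},D_i]$ lies in $N_{i+1}\cap U_{i+1}$, and hence in $A_{i+1}$. So $\chi_{i+1}$ defines an $H_{i+1}$--equivariant commutator map (Appendix, A.1)
$$\varphi_i:N_{i+1}\to(D_i/A_{i+1})^*.$$
Put $N_i=(\ker\varphi_i)^\circ$ and $A_i=(D_i\cap\ker\varphi_i)^\circ$. Both groups are normal in $H_{i+1}$.

By A.1, the character $\chi_{i+1}$ extends to $A_i$. Its extensions form a closed subvariety $\EE_i\subset A_i^*$, which is a torsor under $(A_i/A_{i+1})^*$. By Lang's theorem $\EE_i$ has a rational point. The trace functions of its rational points are all the extensions to $A_i(\Fq)$ of the trace function of $\chi_{i+1}$. So one of these points occurs in $\sigma$. We call it $\chi_i$, and we let $H_i$ be its stabilizer in $H_{i+1}$.

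An element $u\in N_{i+1}$ acts on $\EE_i$ as translation by $\varphi_i(u)|_{A_i}$. Hence $N_i\subset H_i$, and the induction continues.

\begin{lem} \label{reduction}
Put $C_i=D_iD_{i+1}\cdots D_{m-1}$.

\noindent{\rm (a)} $(H_i\cap U)^\circ=N_iC_i$ and $(H_i\cap U_i)^\circ=C_i$.

\noindent{\rm (b)} $C_i/A_i$ is commutative and killed by $p$, and its commutator map is an isogeny.

\noindent{\rm (c)} If $h\in H$, and $\chi_i$ agrees with its $h$--conjugate on $(A_i\cap hA_ih^{-1})^\circ$, then $h\in H_i$.

In particular, $(A_i,\chi_i)$ is an admissible pair for $U_i$, in the sense of A.2.
\end{lem}

\begin{proof}
For $j\geq i$ we have $A_i\subset N_j$, and the commutator pairing between $D_j$ and $N_j$ is trivial. By descending induction on $i$, it follows that $D_j$ fixes $\chi_i$. Thus $C_i\subset H_i$.

By skew-symmetry, $\varphi_i(D_i)\subset(D_i/A_i)^*$. The two groups are connected and have the same dimension, so they are equal. Therefore
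$$H_i\cap N_{i+1}=\varphi_i^{-1}\bigl((D_i/A_i)^*\bigr)=D_i\cdot\ker\varphi_i.$$
The first formula in (a) follows by induction. The second follows by intersecting with $U_i$.

For $j'\leq j$ we have $[D_{j'},D_j]\subset A_{j+1}$, so $C_i/A_i$ is commutative. It is a quotient of $\prod_{j\geq i}D_j/A_j$. Each factor is killed by $p$, because $D_j/A_{j+1}$ is connected and maps to $W_j$ with finite kernel. The pairing has finite kernel on each factor. Distinct factors are orthogonal, since $D_{j'}\subset N_j$ for $j'<j$. This proves (b).

For (c), suppose that $h\in H_{j+1}$ for some $j\geq i$. Then $h$ normalizes $A_j\subset A_i$. By the assumption it fixes $\chi_j$, so $h\in H_j$.
\end{proof}

\sssec{} \label{affine}

Let $L_i\subset L$ be the image of $H_i$. The map $A_i/A_{i+1}\to W_i$ has finite kernel, so $W_i^*$ acts transitively on $\EE_i$. The group $H_{i+1}\cap U$ acts trivially on $W_i^*$, so it acts on $\EE_i$ by translations.

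Hence the quotient $\ol\EE_i=\EE_i/(H_{i+1}\cap U)$ is a torsor under a quotient of $W^*_i$, with a compatible action of $L_{i+1}$. In particular it is affine. Let $a_i\in\ol\EE_i$ be the image of $\chi_i$. Its stabilizer in $L_{i+1}$ is $L_i$. The $H_{i+1}$--orbit of $\chi_i$ is closed if and only if the $L_{i+1}$--orbit of $a_i$ is closed.

Although $\ol\EE_i$ is a perfect variety, invariant theory applies to it. To see this, take a rational, finite-dimensional, $L_{i+1}$--stable space of functions that generates its ring of functions as a perfect ring, and raise these functions to a large $q$-power. This identifies $\ol\EE_i$ with the perfection of a closed subvariety in a representation of $L_{i+1}$.

\ssec{The choice of a point in the building}

\sssec{}

We need invariants of $(x,\sigma)$ that can be compared at different points $x$. Let $N\subset U_x$ be a connected normal subgroup of finite codimension. In A.3 we attach to $\sigma$ a $U_x$--orbit $\omega_\sigma(N)$ of minimal idempotents on $N$. For $r\geq 0$, let $\rho(x,\sigma;r)$ be the rank of the stabilizer of $\omega_\sigma(G_{x,r+})$ in $G_x$. Since $U_x$ is pro-unipotent, this is also the rank of the stabilizer of any single element of the orbit.

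By Lemma~\ref{res}, $\rho$ is non-decreasing in $r$. For large $r$ it equals $l=\rk G$. Put
$$r_c(x,\sigma)=\min\{r\geq 0:\ \rho(x,\sigma;r)\geq c\},\qquad c=1,\dots,l.$$

The orbit $\omega_\sigma(U_i)$ contains the idempotent of the admissible pair $(A_i,\chi_i)$, so $H_iU$ stabilizes it. Conversely, suppose that $h$ stabilizes it. By A.2, the $h$--conjugate of $(A_i,\chi_i)$ agrees with some $U$--conjugate of $(A_i,\chi_i)$. Then $h\in UH_i$ by Lemma~\ref{reduction}(c). Therefore
\begin{equation} \label{ranks}
\rho(x,\sigma;r)=\rk L_i\quad\text{whenever the image of $G_{x,r+}$ is $U_i$.}
\end{equation}

If $x'$ is close to $x$, then $U_x\subset U_{x'}\subset G_{x'}\subset G_x$. Let $\sigma'$ be an irreducible representation of $U_{x'}(\Fq)$ that contains $\sigma$, and suppose that $N\subset U_x$ is normal in $G_{x'}$. By A.3,
\begin{equation} \label{compare}
\omega_{\sigma'}(N)=U_{x'}\cdot\omega_\sigma(N).
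\end{equation}

\begin{lem} \label{minimum}
Among the $(x,\sigma)$ such that $\sigma$ occurs in $\pi$, there is one for which $(r_l,r_{l-1},\dots,r_1)$ is lexicographically minimal.
\end{lem}

\begin{proof}
The numbers $r_c$ are invariant under $G(F)$, so we may keep $x$ in a closed alcove, which is compact. It suffices to show that the following set is closed: the set of $(x,b_1,\dots,b_l)$, with $b_c\geq 0$, for which some $\sigma$ in $\pi$ satisfies $\rho(x,\sigma;b_c)\geq c$ for all $c$.

Let $(x,b)$ lie in the closure. Take a point $(x',b')$ of the set, with representation $\sigma'$, so close to $(x,b)$ that $G_{x'}\subset G_x$ and $G_{x,b_c+}\subset G_{x',b'_c+}$ for all $c$. Let $\sigma$ be an irreducible constituent of the restriction of $\sigma'$ to $U_x(\Fq)$, and let $N=G_{x,b_c+}$.

By Lemma~\ref{res}, the stabilizer of $\omega_{\sigma'}(N)$ in $G_{x'}$ has rank at least $c$. By \eqref{compare}, the same holds for the stabilizer in $G_{x'}$ of an element of $\omega_\sigma(N)$. Hence $\rho(x,\sigma;b_c)\geq c$.
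\end{proof}

\begin{lem} \label{closed}
For $(x,\sigma)$ as in Lemma~\ref{minimum}, all the orbits $L_{i+1}\cdot a_i$ are closed and all the groups $L_i^\circ$ are reductive.
\end{lem}

\begin{proof}
If $L_{i+1}^\circ$ is reductive and the orbit of $a_i$ is closed, then $L_i^\circ$ is reductive by Matsushima's criterion \cite{Ri}. We may therefore suppose that $L_{i+1}^\circ$ is reductive and that the orbit of $a_i$ is not closed. We will derive a contradiction.

\smallskip

\noindent{\bf Step 1.}
By Kempf's theorem (\cite{Ke}, Corollary 3.5 and Theorem 4.2), there is a rational cocharacter $\lambda$ of $L_{i+1}^\circ$ with two properties. The limit $a_\infty=\lim_{c\to 0}\lambda(c)a_i$ exists and lies outside the orbit, and the parabolic subgroup of $L_{i+1}^\circ$ defined by $\lambda$ contains $L_i^\circ$.

Let $T_1$ be a maximal torus of $L_i$. For some $u$ in the unipotent radical of this parabolic, $uT_1u^{-1}$ commutes with $\lambda$. This torus fixes $ua_i$, and hence also $\lim\lambda(c)ua_i=a_\infty$. It does not contain the image of $\lambda$, since $ua_i\neq a_\infty$. So $a_\infty$ is fixed by a torus $T_\infty\subset L_{i+1}$ that contains the image of $\lambda$ and has $\dim T_\infty>\rk L_i$.

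\smallskip

\noindent{\bf Step 2.}
Choose an apartment through $x$ whose split torus lifts $\lambda$, and put $x'=x+\epsilon\lambda$ for small $\epsilon>0$. Use $\lambda$ to grade $W_j$ and $W_j^*$. For $j<m$, the groups $G_{x',s_j+}$ and $G_{x',s_j}$ are the preimages in $G_{x,s_j}$ of $(W_j)_{>0}$ and $(W_j)_{\geq 0}$, respectively. Every torus of $L$ that commutes with $\lambda$ lifts to $G_{x'}$. Let $\sigma'$ be an irreducible representation of $U_{x'}(\Fq)$ that occurs in $\pi$ and contains $\sigma$.

Let $j\geq i$. Let $T\subset L_{j+1}$ be a torus that contains the image of $\lambda$ and fixes a point $o\in\ol\EE_j$. Write $a_j=\xi\cdot o$ with $\xi\in W_j^*$. The limit of $\lambda(c)a_j$ as $c\to 0$ exists; indeed, $\lambda$ fixes $a_j$ when $j>i$.

It follows that the $\lambda$--orbit of $\xi_{<0}\cdot o$ has limits at both $0$ and $\infty$. As $\ol\EE_j$ is affine, this orbit is a point, namely its limit $o$ at $\infty$. So we may take $\xi\in(W_j^*)_{\geq 0}$. If $o$ is the limit of $\lambda(c)a_j$, we may even take $\xi\in(W_j^*)_{>0}$.

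For $h\in T$ we have $ha_j=(h\xi-\xi)\cdot a_j$. Passing to the idempotents of the corresponding admissible pairs, we get
\begin{equation} \label{twist}
h\cdot\omega_\sigma(U_j)=(h\xi-\xi)\otimes\omega_\sigma(U_j).
\end{equation}

\smallskip

\noindent{\bf Step 3.}
Take for $T$ a maximal torus of $L_{j+1}$ containing the image of $\lambda$. It has a fixed point on $\ol\EE_j$, because a stabilizer in $W_j^*\rtimes T$ surjects onto $T$ and so contains a conjugate of $T$. The characters $h\xi-\xi\in(W_j^*)_{\geq0}$ are trivial on $(W_j)_{>0}$. Restricting \eqref{twist} by means of Lemma~\ref{res}, we find that $T$ stabilizes $\omega_\sigma(G_{x',s_j+})$. By \eqref{ranks} and \eqref{compare},
\begin{equation} \label{weak}
\rho(x',\sigma';s_j)\geq\rk L_{j+1}=\rho(x,\sigma;s_j)\qquad(j\geq i).
\end{equation}

Next take $j=i$, $T=T_\infty$ and $o=a_\infty$. Now the characters $h\xi-\xi$ are trivial on $(W_i)_{\geq 0}$, so $T_\infty$ stabilizes $\omega_\sigma(G_{x',s_i})$. We have $G_{x',s_i}=G_{x',s+}$ for some $s$ with $0\leq s<s_i$. Thus
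\begin{equation} \label{strict}
\rho(x',\sigma';s)>\rk L_i.
\end{equation}

Put $d=\rk L_i$. For $c>d$, formula \eqref{ranks} shows that $r_c(x,\sigma)$ is one of the $s_j$ with $j\geq i$. So $r_c(x',\sigma')\leq r_c(x,\sigma)$ by \eqref{weak}. For $c=d+1$ the inequality is strict, by \eqref{strict}. This contradicts the choice of $(x,\sigma)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{exist}]
Take $(x,\sigma)$ as in Lemma~\ref{minimum}, with $G_x\supset I$. Put $P=G_x$, $(A,\chi)=(A_0,\chi_0)$ and $H'=H_0^\circ$. By Lemma~\ref{closed}, the sequence $H_m\supset\dots\supset H_0\supset H'$ is a chain, and the unipotent radical of $H'$ is $(H_0\cap U)^\circ=C_0$. Part (c) is then Lemma~\ref{reduction}(b).
\end{proof}

\section{Proofs-I} \label{proofsI}

\ssec{A substitute for properness}

\sssec{} \label{pointwise}

Equivariance under a connected unipotent group $A$ can be checked pointwise. Indeed, $A$ is an affine space, so a complex on $A\times\cY$ that is constant on each fiber of $\pr:A\times\cY\to\cY$ is a pull-back from $\cY$: the map $\on{Id}\to\pr^!\pr_!$ is invertible on its stalks. The same remark applies to a character that varies in a family.

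Let $(J,\chi)$ be a pair in $H$ with a chain ending at $Q$. Let $\Gamma$ be a subgroup with $Q\subset\Gamma\subset H$, and let $\cY$ be a $\Gamma$--stack. We call a complex $\cK$ on $\Gamma/Q\times\cY$ {\it adapted} if, for every $h\in\Gamma$ and every step of the second kind, its restriction to $\{hQ\}\times\cY$ is equivariant for the $h$--conjugate of $(A^i,\chi)$.

\begin{lem} \label{clean}
Let $\pr:\Gamma/Q\times\cY\to\cY$ be the projection.

\noindent{\rm (a)} If $\cK$ is adapted, then $\pr_!\cK\to\pr_*\cK$ is an isomorphism.

\noindent{\rm (b)} If $\Gamma$ acts on $\cY$ over $X$, then $\pr_!$ commutes with $\Psi$ on adapted complexes on $\Gamma/Q\times\cY^\circ$.
\end{lem}

\begin{proof}
Extending by zero along the closed embedding $\Gamma/Q\times\cY\to H/Q\times(H\overset{\Gamma}\times\cY)$, we may assume that $\Gamma=H$. Factor $\pr$ into the maps
$$H/H^{i+1}\times\cY\to H/H^i\times\cY.$$
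For $j<i$ the group $H^i$ normalizes $(A^j,\chi)$. By base change and Sect.~\ref{pointwise}, the $!$--direct image of $\cK$ on $H/H^i\times\cY$ is therefore adapted for the chain truncated at $H^i$. So we can treat one step at a time. For a step of the first kind the map is proper.

Consider a step of the second kind, and write $A=A^i$. Make the base change $H\to H/H^i$ and translate the $\cY$--coordinate by $h^{-1}$, for $h\in H$. Our map becomes the projection $O\times\cY'\to\cY'$, where $\cY'=H\times\cY$ and $O\subset A^*$ is the closed orbit. The complex $\cK$ is now $(A,\xi)$--equivariant over each $\xi\in O$.

As $O$ is closed, we can extend $\cK$ by zero and replace $O$ by a connected component $\xi_0\cdot(A^{ab})^*$ of $A^*$. Make a further base change along the action map $A\times\cY'\to\cY'$. By Sect.~\ref{pointwise}, $\cK$ turns into its tensor product with the universal character.

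Thus, up to the local system $\xi_0$ and the smooth pull-back along $A\to A^{ab}$, the two direct images become the two Fourier--Deligne transforms of $\cK$, from $(A^{ab})^*\times\cY'$ to $A^{ab}\times\cY'$. The map from the $!$--transform to the $*$--transform is an isomorphism (\cite{Sai}). This gives (a).

For (b) we need that the Fourier transform commutes with $\Psi$. With torsion coefficients, $\Psi$ is composed of pull-backs and a $*$--direct image. The $!$--transform commutes with the former, and the $*$--transform with the latter. The $\ell$-adic statement follows by passing to the limit.
\end{proof}

\begin{lem} \label{uniform}
Let $(J,\chi)$ be a closed pair in $H$, and let $J\subset\Gamma\subset H$. Let $\Gamma$ act on a stack $\cY$ over $X$, and let $\cF$ be a $(J,\chi)$--equivariant complex on $\cY^\circ$. Let $f:Y\to W$ and $g:Y\to\Gamma$ be maps of varieties, and let $\cA$ be a complex on $Y$. Denote by $g\cF$ the pull-back of $\cF$ to $Y\times\cY^\circ$ under $(u,z)\mapsto g(u)^{-1}z$. Then $(f\times\on{id}_\cY)_!$ commutes with $\Psi$ on $\cA\otimes g\cF$.
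\end{lem}

\begin{proof}
Factor $f$ as $Y\overset{(f,g)}\longrightarrow W\times\Gamma\to W\times\Gamma/J\to W$. For the first map, pass to the coordinate $h^{-1}z$ on $\cY$, where $h\in\Gamma$. The complex becomes $\cA\boxtimes\cF$, and the K\"unneth formula applies. So we may assume that $Y=W\times\Gamma$ and that $g$ is the projection.

After base change along itself, the second map becomes the projection $W\times\Gamma\times J\to W\times\Gamma$. The complex becomes
$$\cA(w,hj)\otimes\cF(j^{-1}h^{-1}z)\simeq\bigl(\cA(w,hj)\otimes\chi(j)^{-1}\bigr)\otimes\cF(h^{-1}z).$$
In the coordinate $h^{-1}z$ this is again an external product.

The same formula shows that the direct image on $\Gamma/J\times(W\times\cY^\circ)$ is adapted. Hence Lemma~\ref{clean}(b) applies to the third map.
\end{proof}

\ssec{Proof of Theorem~\ref{main}(a)--(c) and of Theorem~\ref{pairs}}

\sssec{}

Divide the factors of $\Hk^N$ in any way into two groups, of sizes $a$ and $b$. Let $\cA\in\cD_n(G^a)$, let $\cE_1,\dots,\cE_b\in\cD_n$ be elementary, and let $\cS_1,\dots,\cS_b\in\Sat$. Consider the complex
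$$\cF=(\delta\boxtimes\cA)\underset{X}\boxtimes\cF_1,\qquad \cF_1=(\cS_1\boxtimes\cE_1)\underset{X}\boxtimes\dots\underset{X}\boxtimes(\cS_b\boxtimes\cE_b),$$
where $\delta\boxtimes\cA$ is placed on the first group of factors and $\cF_1$ on the second.

\begin{prop} \label{conv}
The functor $m_!$ commutes with $\Psi$ on $r^*\cF$.
\end{prop}

\begin{proof}
Let $\Delta=I_n^{N-1}$ act on $\Hk^N$, the $j$-th copy of $I_n$ acting on the right of the $j$-th factor and on the left of the next one. It acts on $\Conv^N$ in the same way, and $r$ is equivariant. The map $m$ factors through
$$\Conv^N/\Delta=\bK_n\backslash\bG\overset{\bI}\times\dots\overset{\bI}\times\bG/\bK_n,$$
which is ind-proper over $\Hk$. The map $\Conv^N\to\Conv^N/\Delta$ is a pro-smooth base change of $u:\Hk^N\to\Hk^N/\Delta$. So it suffices to show that $u_!$ commutes with $\Psi$ on $\cF$.

Make the base change along $u$ itself. The map becomes the projection $\Delta\times\Hk^N\to\Hk^N$, and the complex becomes the family of $\Delta$--translates of $\cF$. On the first group of factors everything is supported on $(\Hk')^a$. We pass to its cover $X\times(LG/K_n)^a$, as in Sect.~\ref{constant}.

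We are now dealing with the projection
$$(W\times\Delta)\times\Hk^b\to W\times\Hk^b,$$
where $W\subset(LG/K_n)^a$ is a variety. The complex has the form $\cA'\otimes g\cF_1$. Here $\cA'$ is a complex on $W\times\Delta$, and $g:\Delta\to I_n^{2b}$ describes the action on the second group of factors.

By \eqref{fact}, $\cF_1$ is equivariant for the product of the closed pairs attached to the $\cE_j$. This is a closed pair in a product of parahoric subgroups, and it lies in $I^{2b}$. Let $H$ be a sufficiently large finite-dimensional quotient of that product, and let $\Gamma\subset H$ be the image of $I^{2b}$. The kernel of $\Gamma\to I_n^{2b}$ is connected and unipotent, so $g$ lifts to a map of varieties $\Delta\to\Gamma$. Lemma~\ref{uniform} finishes the proof.
\end{proof}

\sssec{}

For $N=3$ and $b=1$, Proposition~\ref{conv} says that \eqref{beta} is invertible when $\cT$ is elementary. Let $\cT=\cA'\circ\cE$ with $\cE$ elementary, and consider
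$$\cA\circ\cA'\circ Z_\cS(\cE)\to\cA\circ Z_\cS(\cT)\to Z_\cS(\cA\circ\cT).$$
The first arrow is invertible. So is the composite, since $\cA\circ\cA'\circ(\cdot)$ is the action of a single object of $\cD(G\times G)$. Hence the second arrow is invertible. The objects $\cT$ for which \eqref{beta} is invertible form a thick subcategory, which therefore contains $\cD^{res}$. Applying this to the kernels $\cA\boxtimes\delta_n$ and $\delta_n\boxtimes\cA$, we obtain (b).

We also get $Z_\cS(\cA'\circ\cE)\simeq\cA'\circ Z_\cS(\cE)$, where $Z_\cS(\cE)$ is elementary by Sect.~\ref{easy}. So $Z_\cS$ preserves $\cD^{res}$, and (a) is proved.

For (c) we may assume that $\cT_j=\cA_j\circ\cE_j$. Consider
$$(\cA_1\circ Z_{\cS_1}(\cE_1))\star(\cA_2\circ Z_{\cS_2}(\cE_2))\to Z_{\cS_1}(\cT_1)\star Z_{\cS_2}(\cT_2)\to Z_{\cS_1\star\cS_2}(\cT_1\star\cT_2).$$
We have just seen that the first arrow is invertible. The composite is invertible by Proposition~\ref{conv} with $N=6$ and $b=2$. Hence \eqref{mu} is invertible. \qed

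\sssec{}

Let us prove Theorem~\ref{pairs}. By Sect.~\ref{easy}, $Z_\chi(\cS)$ lies in $\on{P}_{\chi,\chi}$. Let $\cT_1\in\on{P}_\chi$ and $\cT_2\in\on{P}_{\chi,\chi}$. After increasing $n$, both belong to $\cD_n$. We claim that
\begin{equation} \label{overJ}
Z_{\cS_1}(\cT_1)\underset{J}\star Z_{\cS_2}(\cT_2)\simeq Z_{\cS_1\star\cS_2}(\cT_1\underset{J}\star\cT_2).
\end{equation}

Put $J_n=J/K_n$, a subgroup of $\Delta=I_n$. The product $(\cS_1\boxtimes\cT_1)\underset{X}\boxtimes(\cS_2\boxtimes\cT_2)$ descends to $\Hk^2/J_n$. As in Proposition~\ref{conv}, it is enough to show that the direct image along $\Hk^2/J_n\to\Hk^2/I_n$ commutes with $\Psi$ on this sheaf.

After base change to $\Hk^2$, this map is the projection $I/J\times\Hk^2\to\Hk^2$. Over the coset $hJ$ our sheaf is equivariant for the $h$--conjugate of $(J,\chi)$, acting on the left of the second factor. So it is adapted, and \eqref{overJ} follows from Lemma~\ref{clean}(b).

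By \eqref{overJ}, $\cT\underset{J}\star Z_\chi(\cS)$ is isomorphic to the perverse sheaf $Z_\cS(\cT)$. For $\cT\in\on{P}_{\chi,\chi}$, so is $Z_\chi(\cS)\underset{J}\star\cT$. This gives (a) and (b). The case $\cT_1=\cT_2=\delta_\chi$ gives (c). \qed

\section{Proofs-II} \label{proofsII}

Fix $P$, $H$, $H'$, $(A,\chi)$, $C$ and $V$ as in Proposition~\ref{exist}. We regard complexes on $H'$ as objects of $\cD$, by $!$--pull-back to $P/K_n$ for large $n$. A character of a subgroup is identified with its extension by zero. Tate twists are omitted.

Let $\Fr$ be the Frobenius endomorphism of $H'$. Let $\cL$ be the direct image of the constant sheaf under the Lang map $h\mapsto\Fr(h)h^{-1}$. Its trace function is $|H'(\Fq)|$ times the $\delta$--function at $1$, and it is equivariant for the action $g\mapsto\Fr(h)gh^{-1}$.

\begin{prop} \label{lang}
The complex $\cL\star\chi$ is restricted.
\end{prop}

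\ssec{A Springer sheaf}

\sssec{} \label{borel}

Choose a rational maximal torus $T\subset H'$. Its centralizer is the connected group $M=T\times C^T$. By \cite{CGP}, Theorem B.4.3, $V$ is the product of $V^T$ and a linear representation of $T$ without zero weight.

For a ray $\varrho$ in $X^*(T)\otimes{\mathbb Q}$, let $V_\varrho$ be the sum of the weight spaces with weights in $\varrho$. An equivariant homomorphism of perfect groups can only multiply weights by powers of $p$. Hence the commutator isogeny $V\to V^*$ is a product of isogenies
\begin{equation} \label{weights}
V^T\to(V^T)^*\quad\text{and}\quad V_\varrho\to(V_{-\varrho})^*.
\end{equation}

Let $\mu$ be a cocharacter of $T$ that is nonzero on every nonzero weight of $\on{Lie}H'$. Let $H'_\mu$ be the subgroup of elements contracted to $1$ by $\mu$. It is connected and unipotent, and its formation commutes with passing to $T$--stable subgroups and quotients (\cite{CGP}, Sect.~2.1). Put
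$$J_\mu=A\,H'_\mu,\qquad Q_\mu=M\,J_\mu,\qquad B_\mu=C\,Q_\mu.$$
Then $B_\mu$ is a Borel subgroup of $H'$, and $B_\mu/Q_\mu\simeq V_{\mu<0}$.

The character $\chi$ is trivial on $A_\mu=A\cap H'_\mu$. Indeed, pulling it back under the contraction gives a map ${\mathbb A}^1\to A_\mu^*$ that is constant on $\GG_m$ and trivial at $0$. Hence the character $\chi\boxtimes 1$ of $A\rtimes H'_\mu$ descends to a character $\chi_\mu$ of $J_\mu$. It is fixed by $Q_\mu$.

The pair $(J_\mu,\chi_\mu)$ in $H'$ has a chain ending at $Q_\mu$. The first step is $H'\supset B_\mu$. For the second we use $J_\mu\cap C$, which is the preimage of $V_{\mu>0}$ and is normal in $B_\mu$. The $B_\mu$--orbit of the restriction of $\chi_\mu$ to this subgroup is an orbit of the unipotent group $C$ in an affine variety, so it is closed. By \eqref{weights} its dimension is $\dim V_{\mu>0}=\dim B_\mu/Q_\mu$. Hence $Q_\mu$ has finite index in the stabilizer, and this gives the last step.

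\begin{lem} \label{springer}
Let $\cP'$ be the $!$--direct image of $\Ql\boxtimes\chi_\mu$ under the map $H'\times J_\mu\to H'$, $(h,j)\mapsto hjh^{-1}$. Then $\chi$ lies in the thick subcategory generated by $\cP'$.
\end{lem}

\begin{proof}
Put $Y=H'/Q_\mu$ and $\cX=H'\overset{Q_\mu}\times J_\mu$, a closed subvariety of $Y\times H'$. The sheaf $\Ql\boxtimes\chi_\mu$ descends to a local system $\tilde\chi$ on $\cX$. Let $\cP=\pr_!\tilde\chi$, where $\pr:\cX\to H'$ is the projection.

First, $\cP$ lies in the thick subcategory generated by $\cP'$. Indeed, $H'\times J_\mu\to\cX$ is a torsor under a connected solvable group. Up to a shift, pull-back followed by direct image along it is an iterated cone of multiplications by Chern classes. These classes are nilpotent, and an object is a direct summand of the cone of a high power of such a class.

We now show that $\chi[-2d]$ is a direct summand of $\cP$, where $d=\dim Y=\dim J_\mu/A$. The sheaf $\tilde\chi$ on $Y\times H'$ is adapted for the action of $H'$ on itself by left translations. So $\cP\simeq\pr_*\tilde\chi$ by Lemma~\ref{clean}(a).

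Let $i:A\to H'$ be the embedding. The preimage $\pr^{-1}(A)=Y\times A$ is smooth of codimension $d$ in $\cX$. Hence we have maps
$$\chi[-2d]\to R\Gamma(Y)\otimes\chi[-2d]=i^!\cP\to i^*\cP=R\Gamma_c(Y)\otimes\chi\to\chi[-2d].$$
It is enough to check that their composite, which is a scalar, is not zero.

We compute $T$--equivariantly on the stalk at $1\in A$. The scalar is $\int_Y\alpha$ for a class $\alpha\in H^{2d}_{c,T}(Y)$. The image of $\alpha$ in $H^{2d}_T(Y)$ is the Euler class of the normal bundle of $Y\times A$ in $\cX$. The $T$--fixed points of $Y$ form one orbit of the Weyl group of $H'$. By the localization formula, $\int_Y\alpha$ is the sum of the Weyl group translates of the fraction
$$\frac{\text{product of the weights of $\on{Lie}(J_\mu/A)$}}{\text{product of the weights of $\on{Lie}H'/\on{Lie}Q_\mu$}}.$$
The numerator involves the $\mu$--positive roots of $H'/C$ and the weights of $V_{\mu>0}$. The denominator involves the negative roots and the weights of $V_{\mu<0}$. Since $\dim V_\varrho=\dim V_{-\varrho}$, the fraction is a nonzero constant. Therefore $\int_Y\alpha\neq 0$.
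\end{proof}

\ssec{Proof of Proposition~\ref{lang}}

Put $\cM=\cL\star\chi_\mu$. By the equivariance of $\cL$, we have $\cL\star\cP'\simeq\cA\circ\cM$, where $\cA$ is the constant sheaf on $\{(\Fr(h),h^{-1})\}\subset H'\times H'$. By Lemma~\ref{springer}, it suffices to prove that $\cM$ is restricted.

\sssec{}

Put $\mu'=\Fr\circ\mu$. Then $\Fr(J_\mu)=J_{\mu'}$ and $\Fr^*\chi_{\mu'}=\chi_\mu$. For a subgroup $S\subset H'$, write $\Gamma_S=\{(\Fr(s),s):s\in S\}$.

The complex $\cM$ is equivariant for $\Gamma_{Q_\mu}$ with the trivial character, and for $1\times J_\mu$ with the character $\chi_\mu^{-1}$. These two groups generate the semidirect product
$$\Lambda_0=\Gamma_{Q_\mu}\ltimes(1\times J_\mu)=\Gamma_M\cdot(J_{\mu'}\times J_\mu).$$
So $\cM$ is $(\Lambda_0,\theta_0)$--equivariant for a character $\theta_0$. This character is trivial on $\Gamma_M$ and equals $\chi_{\mu'}\boxtimes\chi_\mu^{-1}$ on $J_{\mu'}\times J_\mu$. Since $T$ is central in $M$, the torus $T\times T$ normalizes $(\Lambda_0,\theta_0)$.

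\begin{lem} \label{support}
The stalks of $\cM$ vanish outside the finitely many sets $O_w=J_{\mu'}\,wM\,J_\mu$, where $w$ runs over the normalizer of $T$ modulo $M$. Each $O_w$ is a single $\Lambda_0$--orbit.
\end{lem}

\begin{proof}
If the stalk at $g$ is not zero, then $\chi_{\mu'}$ agrees with the $g$--conjugate of $\chi_\mu$ on $(J_{\mu'}\cap gJ_\mu g^{-1})^\circ$. This condition is unchanged when $g$ is multiplied by $J_{\mu'}$ on the left or by $Q_\mu$ on the right. By the Bruhat decomposition we may assume that $g=uw$ with $u\in C$.

Put $\nu=w\mu$. Let $V^+$ (resp., $V^-$) be the sum of the weight spaces of $V$ on which $\mu'$ and $\nu$ are both positive (resp., both negative). Using $J_{\mu'}\cap C$ and $Q_\nu\cap C$, we may also assume that the image $\bar u$ of $u$ in $V$ lies in $V^-$.

On the preimage of $V^+$ in $C$, the characters $\chi_{\mu'}$ and $\chi_\nu$ coincide, since their ratio is a $T$--fixed point of $(V^+)^*$. So our condition says that $\bar u$ lies in the kernel of the isogeny $V^-\to(V^+)^*$. This kernel is finite and $T$--stable, so it is fixed by $T$, and hence it is trivial. Thus $u\in A$.

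The last assertion is Lang's theorem for the endomorphism $s\mapsto w^{-1}\Fr(s)w$ of $M$.
\end{proof}

\sssec{}

Let $\tilde O_w$ be the quotient of $\Lambda_0$ by the neutral component of the stabilizer of $w$. It is a finite covering of $O_w$. If $\cM|_{O_w}\neq 0$, then $\theta_0$ descends to $\tilde O_w$, and each cohomology sheaf of $\cM|_{O_w}$ pulls back to a multiple of it.

Let $\cR_w$ be the direct image of $\theta_0$ on $O_w$, extended by zero. A local system is a direct summand of the direct image of its pull-back to a finite covering. Hence $\cM$ lies in the thick subcategory generated by the sheaves $\cR_w$.

Put $\Lambda=(T\times T)\cdot\Lambda_0$ and $T_w=\{(wsw^{-1},s):s\in T\}$. The torus $T_w$ fixes $w$ and normalizes $(\Lambda_0,\theta_0)$. So it acts on $\tilde O_w$, and $\cR_w$ is equivariant for $(\Lambda_0\rtimes T_w,\theta_0\boxtimes1)$. As $\Gamma_T\cap T_w$ is finite, the map $\Lambda_0\rtimes T_w\to\Lambda$ is an isogeny.

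Since $\theta_0$ has finite order, it follows that $\cR_w$ is equivariant for a connected finite central extension of $\Lambda$. Decompose it under the kernel of this extension. We obtain a direct sum of $(\Lambda,\theta)$--equivariant sheaves, for certain characters $\theta$ that extend $\theta_0$.

\sssec{}

Each of these pairs $(\Lambda,\theta)$ is closed in $H\times H$. Indeed, the chains of Proposition~\ref{exist}(b) and Sect.~\ref{borel} use only subgroups of $J_{\mu'}$, respectively $J_\mu$. Applied to one factor at a time, they give a chain for $(\Lambda,\theta)$ ending at $Q_{\mu'}\times Q_\mu$.

Modulo $J_{\mu'}\times J_\mu$, the group $Q_{\mu'}\times Q_\mu$ is the commutative group $T^2\times(V^T)^2$. The image of $\Lambda$ in it is the product of $T^2$ and the graph of $\Fr$ on $V^T$. So the unipotent radical $\Lambda_u$ of $\Lambda$ is normal in $Q_{\mu'}\times Q_\mu$.

The orbit of $\theta|_{\Lambda_u}$ is an orbit of the unipotent group $C^T\times C^T$, so it is closed. By \eqref{weights}, it consists of the twists of $\theta|_{\Lambda_u}$ by all the characters of the graph. Its dimension is therefore $\dim V^T$, which is the codimension of $\Lambda$ in $Q_{\mu'}\times Q_\mu$. Hence $\Lambda$ has finite index in the stabilizer, and the chain can be continued to $\Lambda$.

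Finally, $\Lambda$ is connected and solvable, so an element of $P\times P$ conjugates it into the image of $I\times I$. Thus every summand of $\cR_w$ found above is a two-sided translate of an elementary complex. Therefore $\cM$ is restricted. \qed

\ssec{Proof of Theorem~\ref{main}(e) and of Theorem~\ref{center}}

\sssec{}

Let $\HH'\subset\HH$ be the span of the $f_\cT$ with $\cT$ restricted. It is a two-sided ideal, since $\HH$ is spanned by the measures attached to constant sheaves on double cosets $K_ngK_n$.

If $\HH'\neq\HH$, then $\HH/\HH'$ is a nonzero algebra with local units, so it has a simple module. This is an irreducible smooth representation $\pi$ of $G(F)$ killed by $\HH'$. Apply Proposition~\ref{exist} to $\pi$. By Proposition~\ref{lang}, the Weil complex $\cL\star\chi$ is restricted. Its trace function is a nonzero multiple of that of $\chi$, so it acts on $\pi$ by a nonzero operator. This is a contradiction. \qed

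\sssec{}

Fix $\gamma$ and a Weil object $\cS$. The maps \eqref{beta} and \eqref{mu} respect the Weil structures defined by $\gamma$. Suppose that $\sum c_if_{\cT_i}=0$ for some restricted Weil complexes $\cT_i$. For every restricted Weil complex $\cT$, Theorem~\ref{main}(b) gives
$$\sum c_i\,f_{Z_\cS(\cT_i)}\star f_\cT=\sum c_i\,f_{\cT_i}\star f_{Z_\cS(\cT)}=0.$$
By Theorem~\ref{main}(e), it follows that $\sum c_if_{Z_\cS(\cT_i)}=0$.

So $f_\cT\mapsto f_{Z_\cS(\cT)}$ is a well-defined linear endomorphism $z(\cS)$ of $\HH$. By (b) it commutes with left and right multiplications, that is, $z(\cS)\in\fZ$. By (c), we have $z(\delta)=1$ and $z(\cS_1\star\cS_2)=z(\cS_1)z(\cS_2)$.

Both $z(\cS)$ and $f_\cS$ are additive in exact sequences of Weil objects. A simple Weil object that is not geometrically simple is a direct sum of at least two simple sheaves, permuted cyclically by Frobenius. For such an object $z(\cS)$ and $f_\cS$ both vanish. On a geometrically simple object the Weil structure is unique up to a scalar, which multiplies $z(\cS)$ and $f_\cS$ alike. The functions of these objects, one for each geometric isomorphism class, form a basis of $\HH_{sph}$. Hence $z(\cS)=z_\gamma(f_\cS)$ for a unique algebra homomorphism $z_\gamma$.

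By Theorem~\ref{main}(d), $z_\gamma(f_\cS)$ sends the unit of the Iwahori--Hecke algebra to the function of $Z(\cS)$. By Theorem 1(d) of \cite{Ga1}, it therefore sends the unit of $\HH_{sph}$ to $f_\cS$. \qed

\section{Appendix}

\noindent{\bf A.1.}
We recall Serre duality from the appendix to \cite{Bo}; see also \cite{BD}. For a connected unipotent group $A$, families of characters over perfect schemes are classified by a perfect commutative unipotent group $A^*$, whose neutral component is $(A^{ab})^*$. On connected commutative groups, $A\mapsto A^*$ is an exact duality that preserves dimensions and takes isogenies to isogenies. The dual of a vector space is the perfection of its linear dual. If $A$ is commutative and rational, then $A^*(\Fq)$ is the character group of $A(\Fq)$.

If $A$ is a connected normal subgroup of a connected unipotent group $D$, the sequence $0\to(D/A)^*\to D^*\to A^*$ is exact.

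Let $A\subset D$ be connected normal subgroups of a connected unipotent group $N$, with $[N,D]\subset A$. Let $\chi$ be an $N$--invariant character of $A$. Its pull-back under the commutator $N\times D\to A$ is multiplicative in each variable. It defines the {\it commutator map} $\varphi:N/A\to(D/A)^*$, a homomorphism whose restriction to $D/A$ is skew-symmetric.

The character $\chi$ extends to $D$ if and only if $\varphi$ vanishes on $D/A$. We normalize the sign so that, in this case, $u\in N$ acts on the extensions as translation by $\varphi(u)$.

\medskip

\noindent{\bf A.2.}
Let $N$ be a connected unipotent group. For a pair $(A,\chi)$ in $N$, let $e_\chi$ be the tensor product of $\chi$ and the dualizing complex of $A$. Two pairs $(A,\chi)$ and $(A',\chi')$ {\it agree} if the characters are isomorphic on $(A\cap A')^\circ$. This is equivalent to $e_\chi\star e_{\chi'}\neq 0$.

Let $S$ be the normalizer of $(A,\chi)$ in $N$. The pair is {\it admissible} if $S^\circ/A$ is commutative, its commutator map is an isogeny, and $(A,\chi)$ does not agree with its conjugate by any element outside $S$.

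Let $D_N(N)$ be the conjugation-equivariant derived category of $N$. A closed idempotent in it is an object $e$ with a map $\delta_1\to e$ that becomes invertible after convolution with $e$. Let $\wh N$ be the set of minimal nonzero closed idempotents. We use the following results of \cite{BD}, Sect.~1.

\smallskip

\noindent(1) For an admissible pair, the $!$--integral over $N/S$ of the conjugates of $e_\chi$ is an element $e\in\wh N$. (Admissibility then gives $e\star e_\chi\simeq e_\chi$.)

\noindent(2) Distinct elements of $\wh N$ have zero convolution. Every nonzero complex on $N$ has nonzero convolution with some $e\in\wh N$.

\noindent(3) For $e\in\wh N$, the category $e\star D_N(N)$ is the bounded derived category of a fusion category. In particular, the convolution of two of its nonzero objects is nonzero.

\smallskip

By (1) and (2), two admissible pairs define the same idempotent if and only if one of them agrees with a conjugate of the other. If an algebraic group acts on $N$, the stabilizer of $e$ is the set of $h$ with $(h\cdot e)\star e\neq 0$. It is a constructible subgroup, and hence it is closed.

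\begin{lem} \label{res}
Let $N'\subset N$ be a connected normal subgroup, and let $e\in\wh N$. Then
$$\res_{N'}(e)=\{e'\in\wh{N'}:\ e\star e'\neq 0\}$$
is a single $N$--orbit. If $N''\subset N'$ is also connected and normal in $N$, then $\res_{N''}(e)$ is the union of the sets $\res_{N''}(e')$ for $e'\in\res_{N'}(e)$. The operation $\res$ commutes with automorphisms and with twisting by characters.
\end{lem}

\begin{proof}
Applying (2) on a coset of $N'$, we see that the set is not empty. For $e'\in\res_{N'}(e)$, let $\cK(e')\in D_N(N)$ be the $!$--integral over $u\in N$ of the conjugates $u\cdot e'$. The family $(u\cdot e')\star e'$ vanishes outside the stabilizer $N_{e'}$. Over $N_{e'}$, the map $\delta_1\to e'$ identifies it with the constant family $e'$. Hence $\cK(e')\star e'\simeq R\Gamma_c(N_{e'})\otimes e'$, and so $e\star\cK(e')\neq 0$.

If $e'_1,e'_2\in\res_{N'}(e)$ were not conjugate, (2) would give $\cK(e'_1)\star\cK(e'_2)=0$. This contradicts (3).

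For the second assertion, both sets are $N$--orbits. They meet, because by (2) there is $e''\in\wh{N''}$ with $e\star e'\star e''\neq 0$. The last assertion is clear from the definition.
\end{proof}

\noindent{\bf A.3.}
Let $U$ and $\sigma$ be as in Sect.~\ref{consII}. Suppose that two rational pairs $(A,\chi)$ and $(A',\chi')$ in $U$ occur in $\sigma$. As $\sigma$ is irreducible, for some $u\in U(\Fq)$ the trace function of $e_\chi\star\delta_u\star e_{\chi'}$ acts on $\sigma$ by a nonzero operator. So $(A,\chi)$ agrees with a conjugate of $(A',\chi')$.

By Lemma~\ref{reduction}, some rational admissible pair for $U$ occurs in $\sigma$. By the previous paragraph, its idempotent $e(\sigma)\in\wh U$ depends only on $\sigma$. For a connected normal subgroup $N\subset U$ we define
$$\omega_\sigma(N)=\res_N(e(\sigma)).$$
The previous paragraph and (1) also show that $\omega_\sigma(N)$ contains the idempotent of every rational admissible pair for $N$ that occurs in $\sigma$. The preimage of an admissible pair under a surjection with connected kernel is admissible, so these notions do not depend on the finite-dimensional quotient $U$ of $U_x$.

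In the situation of \eqref{compare}, a pair that occurs in $\sigma$ also occurs in $\sigma'$. Therefore $e(\sigma)\in\omega_{\sigma'}(U_x)$, and \eqref{compare} follows from Lemma~\ref{res}.

\end{document}
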